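\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbr}{\mathbb R}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\A}{\mathcal A}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Nc}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[The Bonnesen problem]
{The Bonnesen problem and volumes of convex bodies with equal
maximal sections and projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

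\begin{abstract}
A problem of Bonnesen (1929) asks whether a convex body in $\bbr^3$
is determined by the areas of its maximal plane sections and of its
projections in all directions. Counterexamples to the analogous
statement are known in even dimensions. We prove that the answer is
negative in $\bbr^3$ and in all higher odd dimensions. In fact, for
$n\ge 3$, $n\ne 4$, these data do not even determine the volume of a
convex body in $\rn$: they remain fixed along a smooth family of
smooth convex bodies with strictly increasing volumes. The same
argument covers sections and projections of any dimension $i\ge 2$,
$i\neq 3$. The proof uses rotation invariance, fractional integrals,
and a functional equation with a shift.
\end{abstract}

\maketitle

\section{Introduction}

Sections and projections are the two standard sources of data in
geometric tomography. An origin-symmetric convex body can be
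recovered from the volumes of its central sections, and also from the
volumes of its projections. These facts go back to Minkowski, Funk,
and Aleksandrov; see \cite{Ga2}. If the body has no center, the
natural substitute for a central section is the largest section in a
parallel family.

Let $K$ be a convex body in $\rn$ and let $\xi$ be a linear subspace
of dimension $i$. We set
\[
M_K(\xi)=\max_{v\in \xi^\perp}\vol_i (K\cap(\xi+v)),\qquad
P_K(\xi)=\vol_i(K|\xi),
\]
where $K|\xi$ is the orthogonal projection of $K$ onto $\xi$. Neither
function changes when $K$ is translated or replaced by $-K$. In the
plane, both reduce to the width, which does not determine $K$. In
1929 Bonnesen asked whether, for $n=3$ and $i=2$, the two functions
together determine the body; see \cite[p.~51]{BF} and \cite{NRZ1}.
One may also ask for less, namely, for the implication
\be\label{impl}
M_K=M_L,\quad P_K=P_L\quad\Longrightarrow\quad \vol_n(K)=\vol_n(L).
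\ee

Each function alone is insufficient. For projections this is seen
from Blaschke's bodies of constant brightness. For maximal sections
the question was raised by Klee \cite{Kl} and answered by Gardner,
Ryabogin, Yaskin, and Zvavitch \cite{GRYZ}. Later, Nazarov, Ryabogin,
and Zvavitch \cite{NRZ2} found non-spherical bodies with constant
$M_K$. The closest result to Bonnesen's question is due to the same
three authors \cite{NRZ1}. For {\it even} $n\ge 4$ and $i=n-1$ they
constructed two essentially different bodies whose maximal sections,
central sections, and projections have equal volumes. One body is
obtained from the other by reflecting a part of the boundary in the
origin, as in \cite{GV, GSW, RY}, so the two volumes are equal. The
parity of $n$ enters through the exponent $(n-2)/2$ in the formula
for a section. When it is an integer, the influence of the reflected
part is described by finitely many moments. As far as we know, no
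odd dimension, including the one in Bonnesen's question, has been
settled, and (\ref{impl}) has not been decided for $i\ge 2$.

We show that {\it the Bonnesen problem has a negative answer for all
$n\ge 3$ and $2\le i\le n-1$. If $i\neq 3$, in particular in
$\bbr^3$, then the implication {\rm(\ref{impl})} is false as well.}

A second motivation comes from comparison problems. By Gardner's
solution of the Busemann--Petty problem in $\bbr^3$ \cite{Ga1}, the
inequality $M_K\le M_L$ implies $\vol_3(K)\le\vol_3(L)$ for
origin-symmetric convex bodies. Lin, Liu, and Xiong \cite{LLX}
recently obtained the same conclusion for $i=2,3$ in every $\rn$.
Zvavitch \cite{Zv} showed that, without symmetry, smaller {\it
central} hyperplane sections and smaller projections do not force
smaller volume. In our examples the data are independent of the
choice of the origin, and they are equal.

The scheme of the proof has parallels in Rubin's work \cite{R} on the
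Busemann--Petty problem in real, complex, and quaternionic spaces.
There, invariance under a group of rotations turns section functions
of different codimensions into members of a single analytic family of
integral operators. Brunn's theorem supplies the information about
parallel sections, and a counterexample is obtained by perturbing the
body with the {\it inverse} operator applied to a function of
controlled sign; see \cite[Sections 3--5]{R}. In our case the group
is $O(n-1)$ and the operators are Riemann--Liouville integrals, whose
order $(i+1)/2$ may be an integer or not.

The new difficulty is that the perturbing function cannot be chosen
freely. Projections link the two points of the meridian that have
opposite normals, whereas a maximal section links the two ends of a
chord. The composition of these links is a shift along the meridian,
and the perturbation must solve a functional equation with this
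shift. We choose the initial body so that the shift has a neutral
fixed point at which the equation is contractive. A non-zero solution
can then start at this point with all derivatives equal to zero.

\subsection*{Plan of the paper and main results}
Section 2 contains the precise setting (Problems {\bf A} and {\bf B})
and background on bodies of revolution, fractional integrals, and the
Nash--Moser theorem. In Section 3 we introduce deformations that
preserve $P_K$ and compute the first variation of $M_K$. Section 4
deals with the resulting functional equation. The main results are
Theorem \ref{main} and Corollaries \ref{corA}, \ref{corB} in Section
5. The questions that we leave open are listed in Remark \ref{open}.
A computation with fractional integrals is placed in the Appendix.

\medskip
\noindent{\bf Notation.} We write $e_1,\dots,e_n$ for the coordinate
unit vectors, $v=(v',v_n)\in\bbr^{n-1}\times\bbr$ for points of
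$\rn$, $\Gr_i(\rn)$ for the Grassmann manifold, and $\kappa_m$ for
the volume of the unit ball in $\bbr^m$. The group $G=O(n-1)$ acts on
$v'$. A convex body is of class $C^\infty_+$ if its boundary is
infinitely smooth and has positive curvature. The $C^m$ norm is
denoted by $\|\cdot\|_m$, and $t_+=\max(t,0)$. A dot indicates the
first variation. Throughout the paper,
\[
2\le i\le n-1,\qquad \nu=(i-1)/2.
\]

\section{Preliminaries}

\subsection{The problems}
Let $K$ and $L$ be convex bodies in $\rn$ such that $M_K=M_L$ and
$P_K=P_L$ on $\Gr_i(\rn)$.

\smallskip
\noindent{\bf Problem A.} {\it Must $L$ be a translate of $K$ or of
$-K$?}

\noindent{\bf Problem B.} {\it Must $K$ and $L$ have the same
volume?}

\smallskip
For $i=1$ both answers are negative because of bodies of constant
width, so this case is excluded. We shall use Brunn's theorem in the
following form: the function $v\mapsto \vol_i(K\cap(\xi+v))^{1/i}$ is
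concave on $K|\xi^\perp$. Thus a critical point or a local maximum at
which this function is positive is a global maximum.

\subsection{Bodies of revolution}
Every $\xi\in\Gr_i(\rn)$ is mapped by an element of $G$ onto
\[
\xi_y=\operatorname{span}\big(\sqrt{1-y^2}\,e_1+ye_n,\;e_2,\dots,e_i\big),
\]
where $y\in[0,1]$ is the length of the projection of $e_n$ onto
$\xi$. All $\xi_y$ are hyperplanes in
$W=\operatorname{span}(e_1,\dots,e_i,e_n)$.

\begin{lemma}\label{red}
If $K$ is a $G$-invariant convex body, then $M_K(\xi_y)$ and
$P_K(\xi_y)$ coincide with the corresponding quantities for the body
$K\cap W$ in $W$.
\end{lemma}
\begin{proof}
The reflection in $W$ belongs to $G$. Hence $K|W=K\cap W$, which
gives the statement for $P_K$. The concave function in Brunn's
theorem is invariant under this reflection, so it attains its maximum
at a point of $W$.
\end{proof}

For $h\in C^\infty[-1,1]$ put
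\be\label{gzr}
g=h-xh',\qquad z=xg+h',\qquad r=\sqrt{1-x^2}\,g.
\ee
Then
\be\label{der}
g'=-xh'',\qquad z'=g+(1-x^2)h'',\qquad (r^2)'=-2xgz'.
\ee
If $g>0$ and $z'>0$, for instance, if $h$ is close to $1$, then
$\theta\mapsto h(\theta_n)$ is the support function on $S^{n-1}$ of
the $C^\infty_+$ body
\[
K_h=\{(v',z(x)):\ |v'|\le r(x),\ -1\le x\le 1\}.
\]
Its principal radii of curvature are $g$, with multiplicity $n-2$,
and $z'$; see \cite[Section 2.5]{Sch}. For any variation $\dot h$ we
have $(1-x^2)\dot g+x\dot z=\dot h$, and therefore
\be\label{var}
(r^2)^{\displaystyle\cdot}\,z'-(r^2)'\,\dot z=2gz'\,\dot h.
\ee

The next fact is the classical source of bodies with equal
brightness.

\begin{lemma}\label{proj}
The function $P_{K_h}$ on $\Gr_i(\rn)$ depends only on
$g(x)^i+g(-x)^i$.
\end{lemma}
\begin{proof}
By Lemma \ref{red} and Cauchy's formula, $P_{K_h}$ is given by the
cosine transform of the curvature function of $K_h\cap W$. This
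transform depends only on the even part of the curvature function. By
(\ref{der}), the latter function is
\[
g^{i-1}z'=g^i-\frac{1-x^2}{ix}\,(g^i)',
\]
and the operator applied here to $g^i$ commutes with $x\mapsto -x$.
\end{proof}

\subsection{Fractional integrals}
For $0<x_0<1$, let $E(x_0)$ be the space of functions in
$C^\infty[0,1]$ that vanish on $[0,x_0]$. We identify them with
smooth functions on $[x_0,1]$ having zero Taylor series at $x_0$. The
Riemann--Liouville operators \cite{SKM}
\[
(I^\alpha\psi)(x)=\frac1{\Gamma(\alpha)}\int_{x_0}^x(x-t)^{\alpha-1}\psi(t)\,dt,
\qquad I^{-\alpha}\psi=I^{N-\alpha}\psi^{(N)},
\]
where $\alpha>0$ and $N>\alpha$ is an integer, act on $E(x_0)$ and
commute with differentiation.

\begin{lemma}\label{frac}
Let $\alpha>0$, $\gamma\ge0$, and $b\in C^\infty[0,1]$. There is a
kernel $k\in C^\infty([0,1]^2)$, independent of $x_0$, with the
following property. For $\psi\in E(x_0)$ and $x_0\le X\le 1$, the
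integral
\[
J=\int_{x_0}^X (X-t)^{\alpha+\gamma-1}\,b(t)\,(I^{-\alpha}\psi)(t)\,dt
\]
is given by
\begin{align}
J&=\Gamma(\alpha)\,b(X)\,\psi(X)+\int_{x_0}^X k(X,s)\,\psi(s)\,ds
&&\text{if }\gamma=0,\label{f0}\\
J&=\int_{x_0}^X (X-s)^{\gamma-1}k(X,s)\,\psi(s)\,ds
&&\text{if }\gamma>0.\label{f1}
\end{align}
In {\rm(\ref{f1})}, $k(X,X)=\Gamma(\alpha+\gamma)\,b(X)/\Gamma(\gamma)$.
The map $b\mapsto k$ is linear, and $\|k\|_m\le C_m\|b\|_{m+N}$ for
all $m$, with a fixed $N$.
\end{lemma}

See the Appendix for the proof.

\subsection{Tame maps}\label{tame}
We use the terminology of Hamilton \cite{Ha}. Spaces of smooth
functions on compact intervals and rectangles, graded by the norms
$\|\cdot\|_m$, are tame spaces \cite[II.1.3]{Ha}. So is $E(x_0)$.
Indeed, it is a tame direct summand of $C^\infty[0,1]$: one subtracts
from a function the Seeley extension \cite{Se} of its restriction to
$[0,x_0]$.

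A continuous map $\Nc$ is {\it tame} if, near each point,
$\|\Nc(\vp)\|_m\le C_m(1+\|\vp\|_{m+d})$ for all $m$, with $d$
independent of $m$. It is {\it smooth tame} if it is smooth and is
tame together with all its derivatives. Such maps are closed under
composition. They include nonlinear differential operators,
substitution of one smooth map into another, and inversion of
diffeomorphisms \cite[II.2]{Ha}. Seeley's operator transfers these
facts from closed manifolds to rectangles. Inverting
$(t,s)\mapsto(t,F(t,s))$, we see that a simple root $s(t)$ of
$F(t,s)=0$ is a smooth tame function of $F$. Integration in one
variable against a fixed integrable weight, and the operators
$I^{\pm\alpha}$, are linear tame maps.

\begin{theorem}[Nash--Moser; {\cite[II.3.1.1 and III.1.1.1]{Ha}}]\label{NM}
Let $E_1,E_2$ be tame spaces, let $U\subset E_1$ be open, and let
$\Nc:U\to E_2$ be smooth tame. Suppose that the equation
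$D\Nc(\vp)\psi=F$ has a unique solution $\psi\in E_1$ for all
$(\vp,F)\in U\times E_2$, and that the map $(\vp,F)\mapsto\psi$ is
continuous and tame. Then $\Nc$ has a smooth local inverse near every
point of $U$.
\end{theorem}

\section{Maximal sections and fractional integrals}

\subsection{The maximal section function}
For $0<y<1$, the hyperplanes of $W$ parallel to $\xi_y$ have the form
$yv_1=\sqrt{1-y^2}\,(v_n-\zeta)$, $\zeta\in\bbr$. The slices
$v_n=\mathrm{const}$ of the corresponding section of $K_h$ are
$(i-1)$-dimensional balls. Hence its volume is
$\kappa_{i-1}\,y^{-i}A(y,\zeta)$, where
\be\label{A}
A(y,\zeta)=\int_{-1}^1\Phi_+^\nu\, z'\,dx,\qquad
\Phi=y^2r^2-(1-y^2)(z-\zeta)^2;
\ee
cf. \cite[Section 2]{NRZ1}. For $y=1$ the same expression is the
volume of the section through the axis. By (\ref{gzr}) and
(\ref{der}),
\begin{align}
\Phi&=(y^2-x^2)g^2-(1-y^2)(h'-\zeta)(2xg+h'-\zeta),\label{Phi}\\
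\Phi_x&=-2z'\,[\,xg+(1-y^2)(h'-\zeta)\,].\label{Phix}
\end{align}

If $h=1$ and $\zeta=0$, then $\Phi=y^2-x^2$. Let $y\in[1/2,1]$, let
$h$ be close to $1$, and let $\zeta$ be small. Then $\Phi_{xx}<0$ and
$\Phi(\pm1)\le 0<\Phi(0)$. Thus $\Phi$ has exactly two zeros
$-X_-<0<X_+$ in $[-1,1]$, both simple, and
\be\label{Q}
\Phi(x)=(X_+-x)(x+X_-)\,Q(x),\qquad Q>0 \text{ on } [-1,1].
\ee
Here $-Q$ is a second divided difference of $\Phi$, that is,
\be\label{Q2}
Q(x)=-\iint_{s,t\ge0,\ s+t\le1}
\Phi_{xx}\big(sX_+-tX_-+(1-s-t)x\big)\,ds\,dt.
\ee

As in \cite{GRYZ}, the maximal sections of a body close to the ball
can be found from the implicit function theorem.

\begin{lemma}\label{sec}
There are a neighborhood $\Hc$ of $1$ in $C^\infty[-1,1]$ and a
number $\zeta_*>0$ such that, for $h\in\Hc$ and $y\in[1/2,1]$, the
equation
\be\label{B}
\int_{-X_-}^{X_+}(h'-\zeta)\,\Phi^{\nu-1}z'\,dx=0
\ee
has a unique solution $\zeta=\zeta(y)$ in $[-\zeta_*,\zeta_*]$.
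Substitute it in $\Phi$, $X_\pm$, $Q$, and put
$\A_h(y)=A(y,\zeta(y))$. Then:

{\rm(i)} $\zeta$, $X_\pm$, $Q$, and $\A_h$ are smooth tame functions
of $h$. Moreover, $X_\pm'>0$ and $X_\pm(1)=1$.

{\rm(ii)} $M_{K_h}(\xi_y)=\kappa_{i-1}\,y^{-i}\A_h(y)$.

{\rm(iii)} The first variation of $\A_h$ is
\be\label{dA}
\dot\A_h(y)=2\nu y^2\int_{-X_-}^{X_+}\dot h\,g\,z'\,\Phi^{\nu-1}dx.
\ee
\end{lemma}
\begin{proof}
(i) Extend $h-1$ to $[-2,2]$ by Seeley's operator, so that the zeros
of $\Phi$ are interior points for $y=1$ too. By Section \ref{tame}
and (\ref{Q2}), $X_\pm(y,\zeta)$ and $Q(x;y,\zeta)$ are smooth tame
in $h$. For $\beta>-1$, the substitution $x=tX_+-(1-t)X_-$ gives
\[
\int_{-X_-}^{X_+}\Phi^\beta F\,dx
=(X_++X_-)^{2\beta+1}\int_0^1[t(1-t)]^\beta\,(Q^\beta F)(x)\,dt.
\]
Hence $A$ and the left side of (\ref{B}) are smooth functions of
$(y,\zeta)$ and are smooth tame in $h$. For $h=1$ the left side of
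(\ref{B}) is $-\zeta$ times a positive function, so $\zeta=0$ is a
simple root, and $X_\pm(y)=y$. This gives the existence, uniqueness,
and tame dependence of $\zeta(y)$, and the inequality $X_\pm'>0$. For
$y=1$ we have $\Phi=r^2$, whence $X_\pm(1)=1$.

(ii) By (\ref{A}) and (\ref{Phix}),
$\Phi_\zeta z'=(1-y^2)[2y^2(h'-\zeta)z'-\Phi_x]$. The integral of
$\Phi^{\nu-1}\Phi_x$ between the zeros vanishes. Therefore
$\partial_\zeta A$ equals the left side of (\ref{B}) multiplied by
$2\nu y^2(1-y^2)$, and Brunn's theorem applies when $y<1$. For $y=1$
the section through the axis is maximal by symmetry.

(iii) Since $\partial_\zeta A=0$ at $\zeta(y)$, we may keep $\zeta$
fixed. Let $y<1$. The zeros of $\Phi$ being simple, we can
differentiate under the integral sign and integrate by parts:
\[
\dot\A_h=\int_{-X_-}^{X_+}(\nu\Phi^{\nu-1}\dot\Phi\, z'+\Phi^\nu\dot z')\,dx
=\nu\int_{-X_-}^{X_+}\Phi^{\nu-1}(\dot\Phi\, z'-\Phi_x\dot z)\,dx.
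\]
By (\ref{var}), $\dot\Phi z'-\Phi_x\dot z=2y^2gz'\dot h$. The case
$y=1$ follows by continuity.
\end{proof}

Given $h\in\Hc$, we define for $y\in[1/2,1]$ and $x,t\in[0,1]$
\begin{align*}
q_\pm(y,x)&=2\nu y^2x\,(gz')(\pm x)\,[(x+X_\mp)\,Q(\pm x)]^{\nu-1},\\
b_\pm(y,t)&=g(\pm t)^{1-i}\int_0^1(1-s)^{\nu-1}
q_\pm\big(y,\,t+s(X_\pm-t)\big)\,ds.
\end{align*}
By (\ref{Q}), for $t\le X_\pm$,
\be\label{b}
(X_\pm-t)^\nu\, b_\pm(y,t)
=2\nu y^2g(\pm t)^{1-i}\int_t^{X_\pm}x\,(gz'\Phi^{\nu-1})(\pm x)\,dx.
\ee
Let $c_\pm(y)=\Gamma(\nu+1)\,b_\pm(y,X_\pm)$, and let $k_\pm(y,s)$ be
the kernel in (\ref{f0}) that corresponds to $\alpha=\nu+1$,
$b=b_\pm(y,\cdot)$, and $X=X_\pm(y)$. All these functions are smooth
in their variables and smooth tame in $h$.

\begin{lemma}\label{coef}
We have
\be\label{c}
c_\pm=2^\nu\,\Gamma(\nu+1)\,y^2X_\pm\,Y_\pm^{\nu-1}\,(z'/g)^\nu>0,
\qquad Y_\pm=X_\pm\pm(1-y^2)\frac{h'-\zeta}{g},
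\ee
where $h'$, $g$, $z'$ are evaluated at $\pm X_\pm$. If $h=1$ or
$y=1$, then
\be\label{eq}
X_+=X_-,\qquad c_+=c_-,\qquad k_+=k_-.
\ee
\end{lemma}
\begin{proof}
At $x=\pm X_\pm$, formulas (\ref{Q}) and (\ref{Phix}) give
$(X_++X_-)Q=|\Phi_x|=2gz'Y_\pm$. Since
$b_\pm(y,X_\pm)=\nu^{-1}g^{-2\nu}q_\pm(y,X_\pm)$, we get (\ref{c}).
For $h=1$, (\ref{eq}) holds by symmetry. Let $y=1$. Then $X_\pm=1$,
$\Phi=r^2$, and, by (\ref{der}), the right side of (\ref{b}) is
\[
-g(\pm t)^{-2\nu}\int_t^1\frac{d}{dx}\,r(\pm x)^{2\nu}\,dx=(1-t^2)^\nu.
\]
Thus $b_+(1,t)=b_-(1,t)=(1+t)^\nu$, and (\ref{eq}) follows.
\end{proof}

\subsection{Deformations that preserve projections}\label{deform}
Suppose that for some $h_0\in\Hc$ and $y_0\in(1/2,1)$,
\be\label{fix}
X_+(y_0)=X_-(y_0)=:x_0.
\ee
Let $g_0=h_0-xh_0'$. For small $\vp\in E(x_0)$ we put $h_\vp=h_0$,
$g_\vp=g_0$ on $[-x_0,x_0]$ and, for $x_0\le x\le1$,
\begin{align*}
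g_\vp(\pm x)^i&=g_0(\pm x)^i\mp i\,x^2\,(I^{-\nu-1}\vp)(x),\\
h_\vp(\pm x)&=h_0(\pm x)-x\int_{x_0}^x[g_\vp(\pm t)-g_0(\pm t)]\,\frac{dt}{t^2}.
\end{align*}
The map $\vp\mapsto h_\vp\in\Hc$ is smooth tame, and
$h_\vp-xh_\vp'=g_\vp$. By Lemma \ref{proj},
\be\label{P}
P_{K_{h_\vp}}=P_{K_{h_0}}.
\ee
The variation of $h=h_\vp$ in a direction $\psi\in E(x_0)$ vanishes
on $[-x_0,x_0]$ and satisfies
\be\label{dh}
\frac{d}{dx}\,\frac{\dot h(\pm x)}{x}
=\pm\, g(\pm x)^{1-i}\,(I^{-\nu-1}\psi)(x),\qquad x_0\le x\le1.
\ee

Let $1/2\le y\le y_0$. Both zeros of the function $\Phi$ built from
$h_0$ lie in $[-x_0,x_0]$, where $h_\vp=h_0$. By the uniqueness in
Lemma \ref{sec},
\be\label{same}
\zeta(y),\ X_\pm(y),\ \A_{h_\vp}(y)\ \text{ do not depend on $\vp$
for }\ 1/2\le y\le y_0.
\ee
In particular, $\A_{h_\vp}-\A_{h_0}$ defines an element of $E(y_0)$,
and $X_\pm$ map $[y_0,1]$ diffeomorphically onto $[x_0,1]$. For
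$h=h_\vp$ and $x=X_+(y)\in[x_0,1]$ we set
\be\label{coefT}
\begin{aligned}
\Psi(x)&=X_-(y), & k_1(x,s)&=\frac{k_+(y,s)-k_-(y,s)}{c_+(y)},\\
w(x)&=\frac{c_-(y)}{c_+(y)}, & k_2(x,s)&=-\frac{k_-(y,s)}{c_+(y)}.
\end{aligned}
\ee
These functions are smooth tame in $\vp$. They define an operator
$T=T_\vp$ by
\be\label{T}
\begin{split}
(T\psi)(x)={}&\psi(x)-w(x)\,\psi(\Psi(x))\\
&+\int_{x_0}^xk_1(x,s)\psi(s)\,ds+\int_x^{\Psi(x)}k_2(x,s)\psi(s)\,ds.
\end{split}
\ee

\begin{lemma}\label{lin}
The derivative of $\vp\mapsto\A_{h_\vp}$ in the direction
$\psi\in E(x_0)$ is
\[
\dot\A(y)=c_+(y)\,(T_\vp\psi)(X_+(y)),\qquad y_0\le y\le1.
\]
It vanishes at $y=1$.
\end{lemma}
\begin{proof}
Insert (\ref{dh}) in (\ref{dA}), change the order of integration, and
use (\ref{b}) and then (\ref{f0}). This gives
\begin{align*}
\dot\A(y)&=\sum_\pm\pm\int_{x_0}^{X_\pm}(X_\pm-t)^\nu\,b_\pm(y,t)\,
(I^{-\nu-1}\psi)(t)\,dt\\
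&=\sum_\pm\pm\Big[c_\pm(y)\,\psi(X_\pm)
+\int_{x_0}^{X_\pm}k_\pm(y,s)\,\psi(s)\,ds\Big],
\end{align*}
which is the required formula. For $y=1$ the two summands cancel by
(\ref{eq}).
\end{proof}

\section{The functional equation}

It is classical that the solutions of an equation
$\psi-w\cdot(\psi\circ\Psi)=F$ are governed by the values of $w$ and
$\Psi'$ at the fixed points of $\Psi$; see \cite{Ku}. The following
conditions describe the situation that we need.

\begin{definition}
Let $C\ge1$ and $\e>0$. An operator {\rm(\ref{T})} with smooth
coefficients, in which $\Psi$ is an increasing diffeomorphism of
$[x_0,1]$, is called $(\e,C)$-admissible if $\e/2\le1-x_0\le2\e$ and,
for $x,s\in(x_0,1)$,
\begin{gather}
\frac1C\le\frac{\Psi(x)-x}{\e(1-x)(x-x_0)^2}\le C,\qquad
\frac1C\le\frac{1-w(x)}{\e(1-x)}\le C,\label{ad1}\\
|k_1(x,s)|\le C\e(1-x),\qquad |k_2(x,s)|\le C.\label{ad2}
\end{gather}
\end{definition}

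\subsection{Choice of the initial body}
On zonal functions, the Minkowski--Funk transform on $S^i$ has the
form
\[
(Rf)(y)=\int_{-1}^1f(yt)(1-t^2)^{\nu-1}dt\Big/\int_{-1}^1(1-t^2)^{\nu-1}dt.
\]
It multiplies $y^{2j}$ by
\[
\mu_j=\frac{1\cdot3\cdots(2j-1)}{i(i+2)\cdots(i+2j-2)}<1,\qquad j\ge1.
\]

\begin{lemma}\label{poly}
If $i\ne3$, there is an even polynomial $f$ such that, with $a=f-Rf$,
\[
a(1)=a'(1)=0,\qquad a''(1)=8,\qquad f'(1)>0,\qquad
\int_0^1xf'(x)\,dx\ne0.
\]
\end{lemma}
\begin{proof}
For $i=2$ the numbers $1-\mu_1,\dots,1-\mu_4$ are $1/2$, $5/8$,
$11/16$, $93/128$. Take
\[
f=-6y^2+16y^4-16y^6+\frac{512}{93}\,y^8.
\]
Then $a=y^2(1-y^2)^2(4y^2-3)$, $f'(1)=4/93$, and the integral equals
$-604/29295$. For $i\ge4$ take
\[
f=\frac{i}{i-1}\Big[y^2-\frac{2(i+2)}{i+3}\,y^4
+\frac{(i+2)(i+4)}{i^2+7i+15}\,y^6\Big].
\]
Then $a=y^2(1-y^2)^2$ and, with $D=(i-1)(i+3)(i^2+7i+15)$,
\begin{gather*}
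f'(1)=\frac{2i(i+1)(i-3)}{D},\\
\int_0^1xf'(x)\,dx=-\frac{2i(i-3)(4i^2+13i+45)}{105\,D}.
\end{gather*}
All the conditions hold in both cases.
\end{proof}

This is the only place where the assumption $i\ne3$ is used. We fix
$f$ and put $p(x)=\int_0^xf(t)\,dt$.

\begin{lemma}\label{base}
Let $i\neq3$. There is a constant $C$ with the following property.
For every sufficiently small $\e>0$ there is an odd polynomial $p_\e$
such that $h_0=1+\e p_\e$ satisfies {\rm(\ref{fix})} with $y_0=1-\e$,
and $T_\vp$ is $(\e,C)$-admissible for all $\vp$ in a neighborhood of
$0$ in $E(x_0)$. Moreover, $p_\e\to p$ in $C^\infty[-1,1]$ as
$\e\to0$.
\end{lemma}
\begin{proof}
For $\lambda\in\bbr^2$ near $0$, let
\[
f_\lambda=f+\lambda_1y^2+\lambda_2y^4,\qquad
a_\lambda=f_\lambda-Rf_\lambda,\qquad
h(x)=1+\e\int_0^xf_\lambda(t)\,dt.
\]
The functions $\zeta$, $X_\pm$, $c_\pm$, $k_\pm$ are jointly smooth
in their variables and in $(\e,\lambda)$. Equations (\ref{B}) and
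(\ref{Phi}) give, in turn,
\[
\zeta=\e Rf_\lambda(y)+O(\e^2),\qquad
X_\pm=y\mp\e(1-y^2)\,a_\lambda(y)+O(\e^2).
\]
Hence, in (\ref{c}),
\[
Y_\pm=y+O(\e^2),\qquad
(z'/g)(\pm X_\pm)=1\pm\e(1-y^2)f_\lambda'(y)+O(\e^2).
\]
By (\ref{eq}), each of $X_--X_+$, $1-c_-/c_+$, and $k_+-k_-$ is the
product of $\e(1-y)$ and a smooth function. We can therefore write
\be\label{DO}
X_--X_+=2\e(1-y^2)\,\Delta,\qquad 1-c_-/c_+=2\e(1-y^2)\,\Omega,
\ee
where $\Delta$ and $\Omega$ are smooth in $(y,\e,\lambda)$, and
\[
\Delta(y,0,\lambda)=a_\lambda(y),\qquad
\Omega(y,0,\lambda)=\nu f'_\lambda(y)-a_\lambda(y)/y.
\]

Extend $\Delta$ smoothly across $y=1$ and consider the system
\[
\Delta(1-\e,\e,\lambda)=0,\qquad \Delta_y(1-\e,\e,\lambda)=0.
\]
It holds at $\e=0$, $\lambda=0$, where its Jacobian in $\lambda$ is
$2(1-\mu_1)(1-\mu_2)\ne0$. Thus it has a solution
$\lambda=\lambda(\e)=O(\e)$. This defines $p_\e$, and (\ref{fix})
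holds with $y_0=1-\e$. On $[y_0,1]$ we have
\[
\Delta=(4+O(\e))(y-y_0)^2,\qquad \Omega=\nu f'(1)+O(\e),\qquad
X_+'=1+O(\e).
\]
Also, $k_+-k_-=O(\e(1-y))$, while $k_-$ and $1/c_+$ are bounded
uniformly in $\e$. By (\ref{DO}) and (\ref{coefT}), the operator
$T_0$ is $(\e,C_0)$-admissible with $C_0$ independent of $\e$.

Now fix $\e$ and let $\vp$ vary. By (\ref{same}), the Taylor series
of $X_\pm$ at $y_0$ do not change, so $\Psi(x)-x$ keeps its double
zero at $x_0$. By (\ref{eq}), the functions $\Psi(x)-x$, $1-w$, and
$k_1$ vanish at $x=1$. Consequently, the two quotients in (\ref{ad1})
and $k_1/(1-x)$ are smooth up to the boundary and depend continuously
on $\vp$ in the uniform norm. The lemma follows with $C=2C_0$.
\end{proof}

\subsection{Solvability}
In the rest of this section $T$ is $(\e,C)$-admissible, and $\e$ is
sufficiently small in terms of $C$. It follows from (\ref{ad1}) and
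(\ref{ad2}) that $(T\psi)(1)=0$ for all $\psi$, and that
\begin{gather}
\int_{x_0}^x|k_1(x,s)|\,ds+\int_x^{\Psi(x)}|k_2(x,s)|\,ds
\le C_1\e\,(1-w(x)),\label{small}\\
\Psi(x)-x\le C_1\e^2(1-w(x)),\label{step}
\end{gather}
where $C_1$ depends only on $C$. We assume that $w>0$ and
$C_1\e\le1/2$. Put
\[
N_m=1+\|w\|_m+\|\Psi'\|_m+\|k_1\|_m+\|k_2\|_m.
\]

\begin{lemma}\label{solv}
For every $F\in E(x_0)$ with $F(1)=0$ and every $\tau\in\bbr$ there
is a unique $\psi\in E(x_0)$ such that $T\psi=F$ and $\psi(1)=\tau$.
It satisfies
\be\label{tamest}
\|\psi\|_m\le L_m\big(\|F\|_m+N_m(\|F\|_1+|\tau|)\big),\qquad m\ge1,
\ee
where $L_m$ depends only on $m$, $\e$, $C$, and an upper bound for
$N_1$.
\end{lemma}
\begin{proof}
{\it Step 1.} Let $\psi\in C^1[x_0,1]$. If $|\psi|$ attains its
maximum at a point $x<1$, then, by (\ref{small}),
\[
\|\psi\|_0\le|(T\psi)(x)|+\big[w(x)+\tfrac12(1-w(x))\big]\|\psi\|_0,
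\]
that is, $\|\psi\|_0\le2|(T\psi)(x)|/(1-w(x))$. Since $(T\psi)(1)=0$,
we get in every case
\be\label{max}
\|\psi\|_0\le|\psi(1)|+2C\e^{-1}\|T\psi\|_1.
\ee

{\it Step 2.} Let $B_m$ be the Banach space of functions in
$C^m[x_0,1]$ whose derivatives of orders $0,\dots,m$ vanish at $x_0$.
The operator $T$ acts on $B_m$, and $\psi\mapsto\psi^{(m)}$ is an
isomorphism of $B_m$ onto $B_0$. For $m\ge1$,
\be\label{diff}
(T\psi)^{(m)}=(1-S_m)\,\psi^{(m)}+R_m\psi,\qquad
S_mu=w\,(\Psi')^m\,(u\circ\Psi),
\ee
where $R_m\psi$ contains only derivatives of $\psi$ of order less
than $m$. Thus $R_m:B_m\to B_0$ is compact.

Put $\omega=w(\Psi')^m$. By (\ref{ad1}), $\Psi'(x_0)=1$ and
\[
\omega(x_0)=w(x_0)\le1-\frac{\e^2}{2C},\qquad
\omega(1)=\Psi'(1)^m\le1-\frac{\e^3}{4C}.
\]
The norm $\|\omega\|_1$ is bounded in terms of $m$ and $N_1$. Hence
$\omega\le\vartheta:=1-\e^3/(8C)$ within some distance $\eta>0$ of
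the endpoints. Elsewhere, $\Psi(x)-x\ge\e\eta^3/C$. For a
sufficiently large $\Lambda$ we therefore have
\[
\omega(x)\,e^{-\Lambda(\Psi(x)-x)}\le\vartheta\quad\text{on }[x_0,1].
\]
This means that $S_m$ has norm at most $\vartheta<1$ on $B_0$ with
the equivalent norm $\max e^{\Lambda x}|u(x)|$. So $1-S_m$ is
invertible, and the norm of its inverse is bounded in terms of the
quantities listed in the lemma.

By (\ref{diff}), $T$ is a Fredholm operator of index $0$ on $B_m$.
Fix $\chi_0\in E(x_0)$ with $\chi_0(1)=1$ and set
$\tilde T\psi=T\psi+\psi(1)\chi_0$. The equation
$\tilde T\psi=F+\tau\chi_0$ is equivalent to the system $T\psi=F$,
$\psi(1)=\tau$. The operator $\tilde T$ has index $0$, and it is
injective by (\ref{max}). Hence it is bijective on every $B_m$,
$m\ge1$, and therefore on their intersection $E(x_0)$.

{\it Step 3.} Below, $\lesssim$ hides constants of the same kind as
$L_m$. Each term of $R_m\psi$ is linear in one derivative
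$\psi^{(j)}$, $j<m$. Its coefficient, or its kernel, is a product of
derivatives of $w,\Psi',k_1,k_2$ whose orders add up to at most
$m-j$. The interpolation inequality
$\|u\|_l\lesssim\|u\|_0^{1-l/m}\|u\|_m^{l/m}$ gives
\[
\|R_m\psi\|_0\lesssim\sum_{j=0}^{m-1}N_m^{1-j/m}\|\psi\|_j
\lesssim\sum_{j=0}^{m-1}(N_m\|\psi\|_0)^{1-j/m}\,\|\psi\|_m^{j/m}.
\]
By Step 2, $\|\psi\|_m\lesssim\|F\|_m+\|R_m\psi\|_0$. Young's
inequality now yields $\|\psi\|_m\lesssim\|F\|_m+N_m\|\psi\|_0$, and
(\ref{tamest}) follows from (\ref{max}).
\end{proof}

\subsection{The homogeneous equation}
To compare volumes, we need to know that the solution of $T\psi=0$ is
almost positive.

\begin{lemma}\label{ker}
Let $\psi\in E(x_0)$, $T\psi=0$, $\psi(1)=1$. There is $\delta>0$,
depending only on $C$, such that on $[x_0,1]$

{\rm(i)} $|\psi(x)|\le\exp(-\delta(1-x)/\e^2)$;

{\rm(ii)} $\psi(x)\ge-C_1\e$;

{\rm(iii)} $\psi(x)\ge1/2$ if $1-x\le\delta\e^2$.
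\end{lemma}
\begin{proof}
(i) Let $\delta<1/(2C_1)$, and denote by $\beta(x)$ the increasing
function on the right side of (i). Suppose that $S=\max|\psi|/\beta$
is attained at a point $x<1$. Note that $S\ge1$. By (\ref{small}) and
(\ref{step}),
\[
S\beta(x)\le\big[1-\tfrac12(1-w(x))\big]S\beta(\Psi(x))
\le S\beta(x)\,e^{(\delta C_1-1/2)(1-w(x))}<S\beta(x),
\]
which is impossible. Hence $S=1$. In particular, $|\psi|\le1$.

(ii) Since $\psi(x_0)=0$, the minimum $\psi_*$ of $\psi$ is attained
at a point $x<1$. There $\psi_*\ge w(x)\psi_*-C_1\e(1-w(x))$, so
$\psi_*\ge-C_1\e$.

(iii) If $x\ge(1+x_0)/2$, then $x-x_0\ge\e/4$, and (\ref{small}),
(\ref{ad1}) give
\[
|\psi(x)-\psi(\Psi(x))|\le2(1-w(x))\le32\,C^2\e^{-2}(\Psi(x)-x).
\]
The iterates of $x$ under $\Psi$ increase to $1$. Summing along them,
we obtain $|\psi(x)-1|\le32\,C^2\e^{-2}(1-x)$. It remains to take
$\delta\le1/(64C^2)$.
\end{proof}

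\section{Bodies with equal data. The main results}

Our main theorem answers both problems at once.

\begin{theorem}\label{main}
Let $n\ge3$, $2\le i\le n-1$, $i\ne3$. There is a smooth family
$K_\tau$, $|\tau|<\tau_0$, of $C^\infty_+$ convex bodies of
revolution in $\rn$ such that
\[
M_{K_\tau}(\xi)=M_{K_0}(\xi),\qquad P_{K_\tau}(\xi)=P_{K_0}(\xi)
\qquad\forall\,\xi\in\Gr_i(\rn),
\]
while $\vol_n(K_\tau)$ is strictly increasing in $\tau$. The bodies
can be chosen arbitrarily close to the unit ball in the $C^\infty$
topology.
\end{theorem}
\begin{proof}
Take a small $\e>0$, and let $h_0$, $y_0$, $x_0$ be given by Lemma
\ref{base}. Let $U$ be a convex open neighborhood of $0$ in $E(x_0)$
on which $T_\vp$ is $(\e,C)$-admissible and $N_1$ is bounded.

{\it Step 1. Construction of the family.} Fix $\chi\in E(y_0)$ with
$\chi(1)=1$. By Lemma \ref{sec} and (\ref{same}), the formula
\[
\Nc(\vp)=\A_{h_\vp}-\A_{h_0}+\vp(1)\,\chi
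\]
defines a smooth tame map $\Nc:U\to E(y_0)$ with $\Nc(0)=0$. By Lemma
\ref{lin}, the equation $D\Nc(\vp)\psi=F$ is equivalent to
\be\label{sys}
\psi(1)=F(1),\qquad
T_\vp\psi=\Big(\frac{F-F(1)\chi}{c_+}\Big)\circ X_+^{-1}.
\ee
The last right side belongs to $E(x_0)$, vanishes at $1$, and is a
tame function of $(\vp,F)$. The coefficients of $T_\vp$ are tame
functions of $\vp$. By Lemma \ref{solv}, the system (\ref{sys}) has a
unique solution, and (\ref{tamest}) is a tame estimate for the map
$(\vp,F)\mapsto\psi$. This map is also continuous. Indeed, if
$(\vp_j,F_j)\to(\vp,F)$, then the solutions $\psi_j$ are bounded in
every $C^m$, and each of their limit points solves (\ref{sys}).

By Theorem \ref{NM}, there is a smooth curve $\vp_\tau$ in $U$ with
$\vp_0=0$ and $\Nc(\vp_\tau)=\tau\chi$. By the last assertion of
Lemma \ref{lin}, $\A_{h_\vp}(1)$ is constant on $U$. Evaluating at
$y=1$, we find that $\vp_\tau(1)=\tau$. Hence
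\be\label{Aeq}
\A_{h_{\vp_\tau}}=\A_{h_0}\quad\text{on }[1/2,1].
\ee
Let $K_\tau$ be the body $K_h$ with $h=h_{\vp_\tau}$.

{\it Step 2. Equality of the data.} The projection functions agree by
(\ref{P}). By (\ref{Aeq}) and Lemma \ref{sec}(ii),
$M_{K_\tau}(\xi_y)=M_{K_0}(\xi_y)$ for $y\ge1/2$. Let
$0\le y\le1/2$. The only maximal section of the unit ball parallel to
$\xi_y$ is the central one, and it lies in the slab $|v_n|\le1/2$. If
$\e$ is small, then, by compactness, the maximal sections of $K_0$
lie in $|v_n|\le2/3$ for all such $y$. Since $x_0\to1$ as $\e\to0$,
the bodies $K_\tau$ and $K_0$ coincide in the slab $|v_n|\le3/4$. By
convexity, they have the same sections by the plane of such a maximal
section and by all nearby parallel planes. By Brunn's theorem, this
section is maximal for $K_\tau$ too. In view of the $G$-invariance,
$M_{K_\tau}=M_{K_0}$ on $\Gr_i(\rn)$.

{\it Step 3. The volume.} The derivative $\psi$ of $\vp_\tau$ at
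$\tau=0$ satisfies $T_0\psi=0$ and $\psi(1)=1$. Let $\dot V$ be the
derivative at $\tau=0$ of
\[
\vol_n(K_\tau)=\kappa_{n-1}\int_{-1}^1r^{n-1}z'\,dx.
\]
Integrating by parts and using (\ref{var}), (\ref{der}), and
(\ref{dh}), we obtain
\begin{align*}
\frac{\dot V}{\kappa_{n-1}}
&=(n-1)\int_{-1}^1r^{n-3}gz'\,\dot h\,dx
=-\sum_\pm\int_{x_0}^1\frac{\dot h(\pm x)}{x}\,
\frac{d}{dx}\,r(\pm x)^{n-1}\,dx\\
&=\int_{x_0}^1(1-x^2)^{(n-1)/2}\,[g_0(x)^{n-i}-g_0(-x)^{n-i}]\,
(I^{-\nu-1}\psi)(x)\,dx.
\end{align*}
We apply (\ref{f1}) with $X=1$, $\alpha=\nu+1=(i+1)/2$,
$\gamma=(n-i)/2$, and
\[
b(x)=\e^{-1}\kappa_{n-1}(1+x)^{(n-1)/2}\,[g_0(x)^{n-i}-g_0(-x)^{n-i}].
\]
This gives
\[
\dot V=\e\int_{x_0}^1(1-s)^{\gamma-1}k(1,s)\,\psi(s)\,ds.
\]
As $\e\to0$, the function $b$ converges in $C^\infty[0,1]$ to
\[
2(n-i)\,\kappa_{n-1}(1+x)^{(n-1)/2}\,(p(x)-xf(x)).
\]
The limit does not vanish at $x=1$, because
$p(1)-f(1)=-\int_0^1xf'\,dx\neq0$ by Lemma \ref{poly}. By Lemma
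\ref{frac}, there is a number $k_*\ne0$, independent of $\e$, such
that $1/2\le k(1,s)/k_*\le2$ on $[x_0,1]$ for all small $\e$.
Substituting $1-s=\e^2t$ and using Lemma \ref{ker}, we get
\[
\frac{\dot V}{k_*\,\e^{1+2\gamma}}\ge\frac14\int_0^\delta t^{\gamma-1}dt
-2\int_0^\infty t^{\gamma-1}\min(C_1\e,\,e^{-\delta t})\,dt.
\]
The constants $\delta$ and $C_1$ do not depend on $\e$, and the last
integral tends to $0$ with $\e$. Thus $\dot V\ne0$ if $\e$ is small
enough. We fix such an $\e$, take $\tau_0$ small, and replace $\tau$
by $-\tau$ if necessary.
\end{proof}

For $i=3$, Problem {\bf A} is handled by the four-dimensional
construction of \cite{NRZ1}. We repeat it with infinitely many
reflected pieces in order to get a continuum of bodies.

\begin{proposition}\label{three}
Let $n\ge4$ and $i=3$. There is a continuum of pairwise non-congruent
$C^\infty_+$ convex bodies of revolution in $\rn$ with the same
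functions $M_K$ and $P_K$.
\end{proposition}
\begin{proof}
Choose non-zero smooth functions $\omega_j$, $j\ge1$, supported in
disjoint closed intervals $J_j\subset(1/4,1/2)$, with
$\sum_j\|\omega_j\|_{j+1}$ small. For $\omega=\sum_js_j\omega_j$,
where $s_1=1$ and $s_j=\pm1$, the set
\[
\{v:\ |v'|^2+(v_n-\omega(|v'|))^2\le1\}
\]
is a $C^\infty_+$ convex body. By Lemma \ref{red}, it suffices to
compare the data for $n=4$. According to \cite[Theorem 3]{NRZ1},
coaxial convex bodies of revolution in $\bbr^4$ with equimeasurable
profiles have the same function $M_K$. Here the profile is the radius
of the slice $v_n=\mathrm{const}$ as a function of $v_n$, and all our
profiles are equimeasurable with that of the ball. A change of $s_j$
replaces the part of the boundary over $\{|v'|\in J_j\}$ by its
reflection in the origin. By Cauchy's formula, $P_K$ is the same for
all choices of signs. Finally, a congruence of two such bodies must
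preserve the axis and the segment $[-e_n,e_n]$ on it, so it takes
$\omega$ to $\pm\omega$. Since $s_1=1$, distinct choices give
non-congruent bodies.
\end{proof}

\begin{corollary}\label{corA}
The Bonnesen problem {\bf A} has a negative answer for all $n\ge3$
and $2\le i\le n-1$. In each case, a continuum of pairwise
non-congruent $C^\infty_+$ bodies share the same data. For
hyperplanes, the functions $M_K$ and $P_K$

in $\bbr^3$: determine neither the body nor its volume;

in $\bbr^4$: do not determine the body {\rm\cite{NRZ1}};

in $\rn$, $n\ge5$: determine neither the body nor its volume.
\end{corollary}

Take two bodies from Theorem \ref{main} and slightly contract the one
with the larger volume. This gives the following statement of
Busemann--Petty type.

\begin{corollary}\label{corB}
Let $n\ge3$, $2\le i\le n-1$, $i\ne3$. There are $C^\infty_+$ convex
bodies $K$ and $L$ in $\rn$ such that $M_K<M_L$ and $P_K<P_L$ on
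$\Gr_i(\rn)$, but $\vol_n(K)>\vol_n(L)$.
\end{corollary}

\begin{remark}\label{open}
We do not know the answer to Problem {\bf B} for $i=3$. Smooth
coaxial bodies of revolution cannot give a counterexample. Indeed, by
\cite[Theorem 3]{NRZ1} and Lemma \ref{red}, such a body has the same
function $M_K$ as its Steiner symmetral along the axis. The symmetral
is origin-symmetric, and so it is determined by $M_K$. Also, in
contrast to \cite{NRZ1}, we make no assertion about central sections.
The question whether a body with {\it constant} $M_K$ and $P_K$ must
be a ball is not settled here.
\end{remark}

\section{Appendix: Proof of Lemma \ref{frac}}

Fix an integer $N>\alpha$ and write
$I^{-\alpha}\psi=I^{N-\alpha}\psi^{(N)}$. After changing the order of
integration we have
\[
J=\int_{x_0}^XH(X,s)\,\psi^{(N)}(s)\,ds,\qquad
H(X,s)=(X-s)^{N+\gamma-1}H_0(X,s),
\]
where
\[
H_0(X,s)=\frac1{\Gamma(N-\alpha)}\int_0^1(1-t)^{\alpha+\gamma-1}\,
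t^{N-\alpha-1}\,b(s+t(X-s))\,dt.
\]
The function $H_0$ is smooth on $[0,1]^2$, is linear in $b$, and does
not involve $x_0$. Moreover,
\[
\|H_0\|_m\le C_m\|b\|_m,\qquad
H_0(X,X)=\frac{\Gamma(\alpha+\gamma)}{\Gamma(N+\gamma)}\,b(X).
\]
We integrate by parts $N$ times. There are no boundary terms at
$s=x_0$, since $\psi\in E(x_0)$.

If $\gamma>0$, the boundary terms at $s=X$ vanish too, and
\[
(-\partial_s)^NH=(X-s)^{\gamma-1}k(X,s).
\]
By the Leibniz rule, $k$ is a linear combination of the functions
$(X-s)^j\partial_s^jH_0$, $0\le j\le N$, in which $H_0$ has the
coefficient $\Gamma(N+\gamma)/\Gamma(\gamma)$. This gives (\ref{f1})
and the value of $k(X,X)$.

If $\gamma=0$, then $H$ is smooth on $[0,1]^2$, and we put
$k=(-\partial_s)^NH$. The only boundary term is
\[
(-\partial_s)^{N-1}H\big|_{s=X}\,\psi(X)=(N-1)!\,H_0(X,X)\,\psi(X)
=\Gamma(\alpha)\,b(X)\,\psi(X),
\]
which gives (\ref{f0}). In both cases the bound for $\|k\|_m$ follows
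from the bound for $\|H_0\|_{m+N}$. \hfill$\square$

\begin{thebibliography}{GRYZ}

\bibitem[BF]{BF} T. Bonnesen and W. Fenchel, {\it Theory of convex
bodies}, BCS Associates, Moscow, Idaho, 1987.

\bibitem[Ga1]{Ga1} R. J. Gardner, A positive answer to the
Busemann--Petty problem in three dimensions, {\it Ann. of Math.}
{\bf 140} (1994), 435--447.

\bibitem[Ga2]{Ga2} R. J. Gardner, {\it Geometric tomography}, 2nd
ed., Cambridge University Press, 2006.

\bibitem[GRYZ]{GRYZ} R. J. Gardner, D. Ryabogin, V. Yaskin, and A.
Zvavitch, A problem of Klee on inner section functions of convex
bodies, {\it J. Differential Geom.} {\bf 91} (2012), 261--279.

\bibitem[GV]{GV} R. J. Gardner and A. Vol\v ci\v c, Tomography of
convex and star bodies, {\it Adv. Math.} {\bf 108} (1994), 367--399.

\bibitem[GSW]{GSW} P. Goodey, R. Schneider, and W. Weil, On the
determination of convex bodies by projection functions, {\it Bull.
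London Math. Soc.} {\bf 29} (1997), 82--88.

\bibitem[Ha]{Ha} R. S. Hamilton, The inverse function theorem of Nash
and Moser, {\it Bull. Amer. Math. Soc. (N.S.)} {\bf 7} (1982),
65--222.

\bibitem[Kl]{Kl} V. Klee, Is a body spherical if its HA-measurements
are constant?, {\it Amer. Math. Monthly} {\bf 76} (1969), 539--542.

\bibitem[Ku]{Ku} M. Kuczma, {\it Functional equations in a single
variable}, PWN, Warsaw, 1968.

\bibitem[LLX]{LLX} C. Lin, Y.-D. Liu, and G. Xiong, An affirmative
solution to the generalized Busemann--Petty problem with subspace
dimensions 2 and 3, arXiv:2608.05621.

\bibitem[NRZ1]{NRZ1} F. Nazarov, D. Ryabogin, and A. Zvavitch,
Non-uniqueness of convex bodies with prescribed volumes of sections
and projections, {\it Mathematika} {\bf 59} (2013), 213--221;
arXiv:1112.3976.

\bibitem[NRZ2]{NRZ2} F. Nazarov, D. Ryabogin, and A. Zvavitch, An
asymmetric convex body with maximal sections of constant volume,
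{\it J. Amer. Math. Soc.} {\bf 27} (2014), 43--68.

\bibitem[R]{R} B. Rubin, Comparison of volumes of convex bodies in
real, complex, and quaternionic spaces, {\it Adv. Math.} {\bf 225}
(2010), 1461--1498; arXiv:0812.1300.

\bibitem[RY]{RY} D. Ryabogin and V. Yaskin, On counterexamples in
questions of unique determination of convex bodies, {\it Proc. Amer.
Math. Soc.} {\bf 141} (2013), 2869--2874.

\bibitem[SKM]{SKM} S. G. Samko, A. A. Kilbas, and O. I. Marichev,
{\it Fractional integrals and derivatives}, Gordon and Breach, 1993.

\bibitem[Sch]{Sch} R. Schneider, {\it Convex bodies: the
Brunn--Minkowski theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem[Se]{Se} R. T. Seeley, Extension of $C^\infty$ functions
defined in a half space, {\it Proc. Amer. Math. Soc.} {\bf 15}
(1964), 625--626.

\bibitem[Zv]{Zv} A. Zvavitch, Simultaneous Busemann--Petty and
Shephard volume comparisons, arXiv:2608.29505.

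\end{thebibliography}

\end{document}
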